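\documentclass[11pt,a4paper]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title{Singular points of rotating self-gravitating liquids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify the singularities of the surface of a homogeneous self-gravitating liquid in rigid rotation, with no assumption of symmetry, connectedness or regularity. The surface is analytic wherever the effective gravity does not vanish. At any other point, the surface is asymptotic to a circular cone of half-angle $\arctan\sqrt2$ or to a right-angled wedge, or else the liquid has zero density and is tangent to a horizontal line. For figures of revolution the last case is impossible. Such a figure has finitely many components, and its only possible singularities are finitely many right-angled equatorial edges and a conical dimple at the center. This determines the local form of the mass-shedding and topology-changing configurations seen in numerical work. For figures with $m$ monotone lobes, we show that a singular tip is always a circular cone.
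\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

We consider an incompressible fluid of constant density which is held together by its own gravity and turns rigidly about the $x_3$-axis with angular velocity $\omega\ge0$. Write $x=(x',x_3)\in\R^2\times\R$, and let $D$ be the set occupied by the fluid in the rotating frame. In suitable units, the sum of the gravitational and centrifugal potentials is
\begin{equation}\label{eqn:V}
 V=U_D+\tfrac12\omega^2|x'|^2,\qquad U_D(x)=\frac1{4\pi}\int_D\frac{dy}{|x-y|},
\end{equation}
and $\nabla V$ is the \emph{effective gravity}. The Euler--Poisson equations and their free boundary condition reduce to
\begin{subequations}\label{eqn:problem}
\begin{alignat}{2}
 \nabla p&=1_D\nabla V&\quad&\text{in }\mathcal D'(\R^3),\label{eqn:balance}\\
 p&=0&&\text{a.e.\ in }\R^3\setminus D,
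\end{alignat}
\end{subequations}
where $p$ is the pressure. A \emph{figure of equilibrium} is a bounded measurable set $D$ of positive volume for which \eqref{eqn:problem} has a solution $p\in L^1(\R^3)$. For a smooth connected body this is the classical condition that $V$ be constant on $\partial D$. The weak formulation has the advantage of being closed under limits; see Lemma~\ref{lem:compact}.

We show in Section~\ref{sec:prelim} that, after a vertical translation and a modification on a null set, $p$ is Lipschitz and
\begin{equation}\label{eqn:normal}
 D=\{p>0\}=\{x:|x_3|<h(x')\}
\end{equation}
for some $h\ge0$. All figures are normalized in this way. We denote the equatorial plane $\{x_3=0\}$ by $\Pi$, and define the \emph{singular set} by
\[
 S=\{a\in\partial D:\nabla V(a)=0\}.
\]

\begin{theorem}\label{thm:main}
Every figure of equilibrium has the following properties.
\begin{enumerate}[label=\rm(\alph*)]
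\item\label{main:reg} {\rm(Analyticity)} $S\subset\Pi$, and near each point of $\partial D\setminus S$ the set $D$ is one side of a real-analytic surface.
\item\label{main:class} {\rm(Classification)} Each $a\in S$ is of exactly one of four types. In suitable orthonormal coordinates $y$ centered at $a$, with $y_3=x_3$, the first three are described by an open cone $K$ and a quadratic form $Q$:
\begin{alignat*}{3}
 &\text{\rm cone:}&\quad K&=\Big\{\sqrt2\,y_1>\sqrt{y_2^2+y_3^2}\Big\},&\quad Q&=\frac{k}{12\sqrt3}\,(2y_1^2-y_2^2-y_3^2),\\
 &\text{\rm dimple:}&K&=\{y_1^2+y_2^2>2y_3^2\},&Q&=\frac1{6\sqrt3}\,(y_1^2+y_2^2-2y_3^2),\\
 &\text{\rm edge:}&K&=\{y_1>|y_3|\},&Q&=\frac k{4\pi}\,(y_1^2-y_3^2).
\end{alignat*}
For cones and edges, either $k=1$, or $k=2$ and $K$ is to be replaced by $K\cup(-K)$. In these three cases
\begin{equation}\label{eqn:asym}
 \nabla V(a+y)=\big(\nabla Q(y)+o(|y|)\big)\log\frac1{|y|}\qquad\text{as }y\to0.
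\end{equation}
As $r\to0$, the sets $r^{-1}(D-a)$ converge to $K$ locally in measure and locally in Hausdorff distance, and their boundaries converge in $C^1$ on compact subsets of $\{\nabla Q\ne0\}$.

At a point of the fourth type, which we call a \emph{needle point},
\[
 \int_{D-a}\frac{dy}{|y|^3}<\infty,\qquad \nabla V(a+y)=My+o(|y|),
\]
where $M$ is a symmetric matrix whose kernel is a horizontal line $\ell$. Moreover $\operatorname{dist}(y,\ell)=o(|y|)$ as $y\to0$ in $D-a$.
\item\label{main:size} {\rm(Size of the singular set)} Cones and dimples are isolated in $S$, and $S$ is covered by countably many Lipschitz curves. If there are no needle points, then $D$ has finitely many components.
\end{enumerate}
\end{theorem}

Neither the angles nor the coefficients of $Q$ depend on $\omega$ or on the global shape of the body. The case $k=1$ corresponds to a liquid on the verge of shedding mass, and $k=2$ to two lobes in contact. A convex figure has positive density at its boundary points and convex tangent cones, so its only possible singularities are single cones and single edges.

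In the presence of symmetry the description is more precise. A \emph{figure of revolution} is one which is invariant under rotations about the $x_3$-axis.

\begin{theorem}[Figures of revolution]\label{thm:axi}
\hfill
\begin{enumerate}[label=\rm(\alph*)]
\item\label{axi:one} A figure of revolution has finitely many components. Its singular set consists of finitely many circles of edge points, and possibly a dimple at the origin.
\item\label{axi:limit} Let $D_n$ be connected figures of revolution with the same volume, contained in a fixed ball. Suppose that $\nabla V_n(a_n)\to0$ for some $a_n\in\partial D_n$. Then, along a subsequence, $D_n$ converges in measure to a figure of revolution which has an edge or a dimple at $\lim a_n$.
\end{enumerate}
\end{theorem}

Thus a liquid of revolution can only shed mass along a right-angled edge, however flat it may be. For lobed figures the answer is different. Let $(\varrho,\vartheta)$ be polar coordinates for $x'$.

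\begin{theorem}[Tips of lobes]\label{thm:tips}
Let $D$ be a figure of equilibrium which is not a figure of revolution. Suppose that, for some integer $m\ge1$, the function $h$ is even and $2\pi/m$-periodic in $\vartheta$ and is nonincreasing for $0\le\vartheta\le\pi/m$. Then every singular point on the ray $\{\varrho>0,\ \vartheta=0\}$ is a cone whose axis lies along that ray.
\end{theorem}

These are classification results, and we do not construct singular figures. In particular, we do not know whether needle points actually occur.

\subsection{Historical discussion}

The explicit solutions of \eqref{eqn:problem} are the spheroids of Maclaurin and the ellipsoids of Jacobi; see \cite{chandra}. Poincar\'e \cite{poincare} and Lyapunov found further series of figures branching from these. The classical theory, including the existence of an equatorial plane of symmetry, is presented in the book of Lichtenstein \cite{lichtenstein}, where the surface is assumed from the outset to have some regularity.

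Numerical continuation indicates that the non-ellipsoidal series do not remain smooth. The triangular and square series \cite{eh} and the pear-shaped series \cite{ehs} end when the effective gravity vanishes at an equatorial point, and the dumbbell series \cite{ehs} develops a neck which closes. Eriguchi and Sugimoto \cite{es} computed a series of figures of revolution which pinches at the center and turns into a ring, as predicted by Bardeen \cite{bardeen}. Ansorg, Kleinw\"achter and Meinel \cite{akm} found that each of the axisymmetric series they followed has a mass-shedding limit at one end, and changes topology in the other direction. This raises the question of which singular shapes the equations allow. For gaseous stars, whose density is continuous, the free surface has been studied by Caffarelli and Friedman \cite{cf} and by Chanillo and Weiss \cite{cw}. The jump in the density of a liquid produces the logarithm in \eqref{eqn:asym}, and it is this term that fixes the angles.

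The two-dimensional version of \eqref{eqn:problem} describes rotating vortex patches. There Overman \cite{overman} argued by asymptotic analysis that a corner must be a right angle or a cusp, and Wang, Zhang and Zhou \cite{wzz} proved the right-angle law for Lipschitz patches. Hassainia, Masmoudi and Wheeler \cite{hmw} constructed global curves of rotating patches with analytic boundaries, and Huang, Tong and Zheng \cite{htz} have recently constructed patches with corners.

The closest earlier work concerns the unstable obstacle problem $\Delta u=-1_{\{u>0\}}$. Monneau and Weiss \cite{mw} divided the points where $u=|\nabla u|=0$ into three classes, according as $u$ is much larger than, comparable to, or much smaller than the square of the distance. Already in the plane all three classes occur \cite{aw,asw3}. Andersson, Shahgholian and Weiss \cite{asw2,asw3} analyzed the first class. In three dimensions they proved that the blow-up limit is unique, and is up to rotation and scaling one of the three quadratic forms in Theorem~\ref{thm:main}. Section~\ref{sec:infinite} uses their idea of following the quadratic harmonic part of the solution from one scale to the next.

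Their results do not apply directly to \eqref{eqn:problem}, because $1_D$ is not a function of $V$. The fluid fills only some components of a superlevel set, and different components, possibly infinitely many, may belong to different levels. Nor do we know in advance that a singular point belongs to the first class. To our knowledge, Theorem~\ref{thm:main} is the first classification of all the singular points of a three-dimensional liquid figure of equilibrium.

\subsection{Outline of the proof}

The proof is organized around a single monotone quantity. By \eqref{eqn:normal}, the vertical gravity $-\partial_3V$ is the potential of a positive measure in the upper half-space. At a point $a\in\Pi$, its vertical derivative is therefore governed by an integral with a nonnegative integrand,
\[
 \int_{\R^2}\frac{h(a'+y')}{\big(|y'|^2+h(a'+y')^2\big)^{3/2}}\,dy'\in(0,\infty],
\]
which we call the \emph{vertical tide} at $a$. If it is finite, a Gronwall-type argument shows that all the second derivatives of $V$ exist at $a$, and $a$ is a needle point. If it is infinite, then the restriction of $V$ to $D\cap\Pi$ is strongly \emph{sub}harmonic near $a$, even though $V$ is superharmonic in $D$. This prevents small components from forming near $a$, and forces the fluid to fill one or both halves of a quadratic cone at every scale. The coefficients of the cone then obey an ordinary differential equation, up to a small error.

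Section~\ref{sec:prelim} establishes \eqref{eqn:normal}, treats the regular points, and introduces the truncated tidal tensor. Sections~\ref{sec:finite} and \ref{sec:infinite} deal with finite and infinite vertical tide. In Section~\ref{sec:proofs} we prove the three theorems.

\section{Formulation and preliminaries}\label{sec:prelim}

Throughout, $D$ is a figure of equilibrium. By standard potential theory, $V\in W^{2,q}_{\rm loc}\cap C^{1,\gamma}_{\rm loc}$ for all $q<\infty$ and $\gamma<1$, and
\begin{equation}\label{eqn:poisson}
 \Delta V=2\omega^2-1_D.
\end{equation}
We write $\Delta'=\partial_1^2+\partial_2^2$. The letters $c,C$ denote positive constants which may depend on the figure and on the point being studied.

\subsection{The pressure}

\begin{lemma}[Superlevel sets]\label{lem:pressure}
The pressure is Lipschitz and nonnegative, $2\omega^2<1$, and $D=\{p>0\}$ up to a null set. On each component $D_i$ of $\{p>0\}$ we have $p=V-c_i$ for a constant $c_i$, and $D_i$ is a component of $\{V>c_i\}$.
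\end{lemma}
\begin{proof}
By \eqref{eqn:problem}, $p$ has a Lipschitz representative with compact support. The open set $\{p\ne0\}$ is contained in $D$ up to a null set. On it $p-V$ is locally constant and $\Delta p=2\omega^2-1$. Integrating by parts and symmetrizing,
\[
 \int p\,dx=-\int_Dx_3\,\partial_3U_D\,dx=\frac1{8\pi}\int_D\int_D\frac{(x_3-y_3)^2}{|x-y|^3}\,dx\,dy>0.
\]
So $\{p>0\}$ is nonempty. The maximum principle on this set gives $2\omega^2<1$, and the minimum principle then shows that $\{p<0\}$ is empty.

Almost everywhere on $D\cap\{p=0\}$ we have $\nabla V=\nabla p=0$, and hence $\nabla^2V=0$. By \eqref{eqn:poisson} this set is null. Finally, $V=c_i$ on $\partial D_i$, so $D_i$ is both open and relatively closed in $\{V>c_i\}$.
\end{proof}

From now on $D=\{p>0\}$. We will often use Lemma~\ref{lem:pressure} in the following form:
\begin{equation}\label{eqn:connect}
 \text{a connected set which meets $D_i$, and on which $V>c_i$, is contained in $D_i$.}
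\end{equation}

\subsection{Equatorial symmetry}

The next lemma is Lichtenstein's symmetry theorem. To avoid any regularity assumption we use the first variation under continuous Steiner symmetrization, as in \cite{chvy,gpsy}.

\begin{lemma}[Symmetry and vertical gravity]\label{lem:sym}
After a vertical translation, \eqref{eqn:normal} holds. For $x_3\ne0$,
\begin{equation}\label{eqn:vertical}
 -\frac{\partial_3V(x)}{x_3}=\frac1\pi\int_{\R^2}\frac{h(y')\,dy'}{d_+d_-(d_++d_-)},\qquad d_\pm=\big|x-(y',\pm h(y'))\big|.
\end{equation}
In particular, if $D\subset B_R$, then
\begin{equation}\label{eqn:b0}
 -\frac{\partial_3V(x)}{x_3}\ge b_0:=\frac{|D|}{32\pi R^3}\qquad\text{in }B_R\setminus\Pi.
\end{equation}
\end{lemma}
\begin{proof}
Each $x\in D$ lies in a maximal open vertical segment contained in $D$. Let $\zeta(x)$ be the height of its midpoint. The heights of the endpoints are semicontinuous in $x$, so $\zeta$ is measurable. Since $p$ vanishes at both ends of the segment, $\partial_3U_D=\partial_3p$ has integral zero along it. Therefore
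\begin{equation}\label{eqn:steiner}
 0=-\int_D\zeta\,\partial_3U_D\,dx=\frac1{8\pi}\int_D\int_D\big(\zeta(x)-\zeta(y)\big)\frac{x_3-y_3}{|x-y|^3}\,dx\,dy.
\end{equation}
Consider two segments $I,J$ at horizontal distance $d>0$, with the midpoint of $I$ higher than that of $J$ by $\delta>0$. Let $T$ be the convolution of the indicator functions of the two centered intervals of lengths $|I|$ and $|J|$. It is even and nonincreasing on $[0,\infty)$, and
\[
 \int_I\int_J\frac{x_3-y_3}{|x-y|^3}\,dy_3\,dx_3=\int_0^\infty\frac{s\,\big(T(s-\delta)-T(s+\delta)\big)}{(d^2+s^2)^{3/2}}\,ds>0.
\]
Thus every pair of segments with different midpoint heights contributes a positive amount to \eqref{eqn:steiner}. It follows that $\zeta$ is constant almost everywhere, and we translate so that the constant is zero.

Now $D$ agrees with a set $\{|x_3|<h(x')\}$ up to a null set, and $V$ is even in $x_3$. Integrating in $y_3$ gives
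\[
 -\partial_3V=\frac1{4\pi}\int_{\R^2}\Big(\frac1{d_+}-\frac1{d_-}\Big)\,dy'.
\]
This is \eqref{eqn:vertical}, because $d_-^2-d_+^2=4x_3h$, and \eqref{eqn:b0} follows from $d_\pm\le2R$. Since $V$ decreases with $|x_3|$, \eqref{eqn:connect} shows that $x\in D$ implies $\{x'\}\times[-|x_3|,|x_3|]\subset D$. So \eqref{eqn:normal} holds exactly.
\end{proof}

\subsection{Regular points}

We use the following case of a theorem of Kinderlehrer, Nirenberg and Spruck \cite[Theorem~3.1]{kns}, which was applied to vortex patches in \cite{hmw}. Let $u$ be $C^1$ near a $C^1$ hypersurface $\Gamma$, and $C^2$ up to $\Gamma$ from each side. If $\Delta u$ is constant on each side, and $u=0$ and $\nabla u\ne0$ on $\Gamma$, then $\Gamma$ is analytic.

\begin{lemma}[Analyticity]\label{lem:regular}
Theorem~\ref{thm:main}\ref{main:reg} holds. Each point of $\partial D\setminus S$ has a neighborhood which meets only one component of $D$.
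\end{lemma}
\begin{proof}
The inclusion $S\subset\Pi$ follows from \eqref{eqn:b0}. Let $a\in\partial D\setminus S$. Using $V$ as a local coordinate, choose a neighborhood $W$ of $a$ in which all the sets $W\cap\{V>s\}$ are connected. If $D_i$ meets $W$, then $D_i\cap W=W\cap\{V>c_i\}$ by \eqref{eqn:connect}. These sets are nested, so only one component meets $W$, and for it $c_i=V(a)$. Thus $\partial D$ is a $C^{1,\gamma}$ surface near $a$.

Up to harmonic functions, the first derivatives of $U_D$ near $a$ are single layer potentials of H\"older continuous densities on this surface. They are therefore $C^1$ up to the surface from each side \cite{gunter}, and the theorem above applies to $V-V(a)$.
\end{proof}

\subsection{The tidal tensor}\label{sec:tidal}

In the rest of this section and in Sections~\ref{sec:finite} and \ref{sec:infinite}, we fix $a\in S$. We move the origin to $a$, and subtract a constant from $V$ so that
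\[
 V(0)=0,\qquad\nabla V(0)=0.
\]
The centrifugal potential still has Hessian $\omega^2P$, where $P=\diag(1,1,0)$. For $r>0$ define
\begin{align}
 A_r&=\frac1{4\pi}\int_{D\setminus B_r}\frac{3y\otimes y-|y|^2I}{|y|^5}\,dy,\label{eqn:A}\\
 b(r)&=\mu(\{|y'|\ge r\}),\qquad d\mu=\frac{h(y')}{(|y'|^2+h(y')^2)^{3/2}}\,dy'.\label{eqn:b}
\end{align}
The matrix $A_r$ is the Hessian at the origin of the potential of $D\setminus B_r$. It is trace-free, and by symmetry $e_3$ is one of its eigenvectors. As $r$ decreases to $0$, $b(r)$ increases to the vertical tide $b(0)$.

\begin{lemma}[Expansion at scale $r$]\label{lem:taylor}
For $|y|\le r$,
\begin{equation}\label{eqn:taylorfine}
 \big|\nabla V(y)-(A_{2r}+\omega^2P)y\big|\le C|D\cap B_{2r}|^{1/3}+Cr^2\int_{D\setminus B_{2r}}\frac{dx}{|x|^4}.
\end{equation}
There is an absolute constant $C_0$ such that, for $|y|\le r$,
\begin{equation}\label{eqn:taylor}
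 |\nabla V(y)-A_ry|\le C_0r,\qquad\big|V(y)-\tfrac12y\cdot A_ry\big|\le C_0r^2.
\end{equation}
Finally,
\begin{equation}\label{eqn:harnack}
 -\frac{\partial_3V(y)}{y_3}\ge\frac{b(r)}{16\pi}\qquad\text{for }|y|\le r,\ y_3\ne0.
\end{equation}
\end{lemma}
\begin{proof}
The gradient of the potential of a set $E$ is bounded by $C|E|^{1/3}$. The third derivatives of the potential of $D\setminus B_{2r}$ are bounded in $\overline{B_r}$ by $C\int_{D\setminus B_{2r}}|x|^{-4}\,dx$. Splitting $D$ along $\partial B_{2r}$ and estimating $\nabla V(y)-\nabla V(0)$ gives \eqref{eqn:taylorfine}. Its right hand side is at most $Cr$, while $|A_{2r}-A_r|\le C$ and $\omega^2<1/2$. This gives the first estimate in \eqref{eqn:taylor}, and the second follows by integration.

In \eqref{eqn:vertical}, if $|x|\le r\le|y'|$, then $d_\pm\le2(|y'|^2+h^2)^{1/2}$. Discarding the rest of the integral gives \eqref{eqn:harnack}.
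\end{proof}

\section{Finite vertical tide}\label{sec:finite}

A tall column of fluid contributes much more to the horizontal entries of $A_r$ than it does to $b(r)$. However, a tall column needs a large pressure at its base, and the pressure is in turn controlled by $A_r$. This closes the following estimate.

\begin{lemma}[The vertical tide controls all tides]\label{lem:gronwall}
If $b(0)<\infty$, then $\int_D|y|^{-3}\,dy<\infty$.
\end{lemma}
\begin{proof}
Let $N(r)=1+\int_{D\setminus B_r}|y|^{-3}\,dy$. By \eqref{eqn:A} and \eqref{eqn:taylor}, $|\nabla V|\le CrN(r)$ in $B_r$. Since $p(0)=0$ and $|\nabla p|\le|\nabla V|$, we get $p(y',0)\le C|y'|^2N(|y'|)$. On the other hand, integrating \eqref{eqn:b0} along a vertical segment gives $p(y',0)\ge\frac12b_0h(y')^2$. Hence
\begin{equation}\label{eqn:height}
 h(y')^2\le C|y'|^2N(|y'|).
\end{equation}
The region $\{|y'|<r\le|y|\}$ contributes at most an absolute constant to $N(r)$. For the remaining columns we use
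\[
 \int_{-h}^h\frac{dy_3}{|y|^3}=2\Big(1+\frac{h^2}{|y'|^2}\Big)\frac{h}{(|y'|^2+h^2)^{3/2}}
\]
and \eqref{eqn:height} to obtain
\[
 N(r)\le C_1+C_1\int_{|y'|\ge r}N(|y'|)\,d\mu(y').
\]
As $\mu$ is finite and absolutely continuous, there is $r_0>0$ with $C_1\mu(\{|y'|<r_0\})\le\frac12$. Since $N$ is nonincreasing, for $r<r_0$ we have
\[
 N(r)\le C_1+C_1b(0)N(r_0)+\tfrac12N(r).
\]
So $N$ is bounded.
\end{proof}

\begin{proposition}[Needle points]\label{prop:needle}
If $b(0)<\infty$, then the origin is a needle point. The matrix $M$ has $e_3$ as an eigenvector, $M_{33}<0$, and $\tr M=2\omega^2$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:gronwall}, $A_r$ converges to a trace-free matrix $A_0$ as $r\to0$, and $|D\cap B_r|=o(r^3)$. By dominated convergence, $r\int_{D\setminus B_{2r}}|x|^{-4}\,dx\to0$. Hence \eqref{eqn:taylorfine} gives
\[
 \nabla V(y)=My+o(|y|),\qquad M=A_0+\omega^2P.
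\]
By \eqref{eqn:b0}, $M_{33}\le-b_0$. As $\tr M=2\omega^2\ge0$, the matrix $M$ also has a positive eigenvalue. So its kernel is horizontal and at most one-dimensional.

Let $y_j\in D$ with $y_j\to0$ and $y_j/|y_j|\to e$. Such sequences exist because $0\in\partial D$ and $0\notin D$. Suppose that $Me\ne0$. For small $\delta>0$ and large $j$, the vector $\nabla V$ is nonzero and makes an angle less than $\pi/4$ with $Me$ throughout $B_{\delta|y_j|}(y_j)$. Within this ball, $V$ increases along every ray from $y_j$ which makes an angle less than $\pi/4$ with $Me$. By \eqref{eqn:connect}, these segments lie in $D$. They fill a volume $c|y_j|^3$, which contradicts $|D\cap B_r|=o(r^3)$.

Thus $Me=0$ for every limiting direction $e$. It follows that $\ell=\ker M$ is a line and that $D$ is tangent to it.
\end{proof}

\section{Infinite vertical tide}\label{sec:infinite}

In this section we assume that $b(0)=\infty$. We set $r=e^{-t}$ and write
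\[
 A(t)=A_r,\qquad q_t(\xi)=\tfrac12\xi\cdot A(t)\xi,\qquad\Sigma_t=\{\xi\in\Sph:r\xi\in D\}.
\]
Matrices carry the Frobenius norm. Evaluating \eqref{eqn:taylor} and \eqref{eqn:harnack} at $y=re_3$ gives
\begin{equation}\label{eqn:beta}
 \beta(t):=-A_{33}(t)\ge\frac{b(r)}{16\pi}-C_0\longrightarrow\infty.
\end{equation}
In particular $|A(t)|\to\infty$. Since $A$ is trace-free, its eigenvalues $\lambda_1\ge\lambda_2\ge\lambda_3$ satisfy
\begin{equation}\label{eqn:eig}
 |A|/\sqrt6\le\lambda_1,\,-\lambda_3\le|A|.
\end{equation}

\subsection{Filling the cone}

We need an elementary property of quadratic forms. Let $e$ be a unit eigenvector for $\lambda_1$. For a unit vector $v\perp e$,
\[
 q_t(\pm e\cos\phi+v\sin\phi)=q_t(e)\cos^2\phi+q_t(v)\sin^2\phi.
\]
Consequently,
\begin{equation}\label{eqn:arc}
 \text{if $\pm\xi\cdot e\ge0$, then $q_t$ is nondecreasing along the shortest arc from $\xi$ to $\pm e$.}
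\end{equation}

\begin{lemma}[Filling]\label{lem:fill}
There are $r_0>0$ and $k\in\{1,2\}$ with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item\label{fill:a} At most two components of $D$ meet $B_{r_0}$, and $D\cap B_{r_0}$ is a union of components of $\{V>0\}\cap B_{r_0}$.
\item\label{fill:b} For $r=e^{-t}<r_0$,
\begin{equation}\label{eqn:k}
 1_{\Sigma_t}(\xi)+1_{\Sigma_t}(-\xi)=
 \begin{cases}k&\text{if }q_t(\xi)>C_0,\\0&\text{if }q_t(\xi)<-C_0.\end{cases}
\end{equation}
\item\label{fill:c} If $k=1$, then $\lambda_2(t)\le2C_0$ for $r<r_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L=8C_0$. The function $V$ is smooth in $D$, and \eqref{eqn:harnack} gives $-\partial_3^2V\ge b(r)/16\pi$ on $D\cap\Pi\cap B_r$. For all small $r$ we therefore have
\begin{equation}\label{eqn:subharmonic}
 \Delta'V=2\omega^2-1-\partial_3^2V\ge4L\qquad\text{on }D\cap\Pi\cap B_r.
\end{equation}
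We now apply Caffarelli's nondegeneracy argument \cite{caffarelli} within the plane $\Pi$. Let $D_i$ be a component which meets $B_{r/2}$. By \eqref{eqn:normal} it contains a point $x\in\Pi\cap B_{r/2}$. The function $V(y)-L|y-x|^2$ is subharmonic on the planar open set $D_i\cap\Pi\cap B_r$. It exceeds $c_i$ at $x$, and is at most $c_i$ on $\partial D_i$. So its maximum over the closure of this set is attained at a point $x^*\in D_i$ with $|x^*|=r$, where
\[
 V(x^*)>c_i+\tfrac14Lr^2=c_i+2C_0r^2.
\]
Let $e$ be a unit eigenvector for $\lambda_1(t)$. By \eqref{eqn:arc} and \eqref{eqn:taylor}, there is an arc on $\partial B_r$ from $x^*$ to one of the points $\pm re$ along which $V>c_i$. By \eqref{eqn:connect}, $D_i$ contains that point.

Thus at most two components meet $B_{r/2}$. At least one does, and so at least one of $\pm e$ belongs to $\Sigma_t$, for every small $r$. Choose $r_0$ so small that every component meeting $B_{r_0}$ has the origin on its boundary. These components have $c_i=V(0)=0$, which proves \ref{fill:a}. The second case of \eqref{eqn:k} follows from \eqref{eqn:taylor}.

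Decrease $r_0$ so that $\lambda_1>2C_0$ for $r<r_0$, and let $k(t)\in\{1,2\}$ be the number of the points $\pm e$ in $\Sigma_t$. If $q_t(\xi)>C_0$ and $\pm\xi\cdot e\ge0$, then $V>0$ on the arc from $r\xi$ to $\pm re$. By \ref{fill:a}, $\xi\in\Sigma_t$ if and only if $\pm e\in\Sigma_t$. This gives the first case of \eqref{eqn:k} with $k=k(t)$.

For fixed $\xi$, the inequality $q_t(\xi)>C_0$ persists for nearby $t$, so $V>0$ on short radial segments through $\pm r\xi$. By \ref{fill:a} again, $k(t)$ is locally constant, and hence constant. Finally, if $\lambda_2>2C_0$, there is $\xi\perp e$ with $q_t(\xi)>C_0$. It is joined to both $e$ and $-e$, and so $k=2$.
\end{proof}

For a nonzero trace-free symmetric matrix $M$, define
\begin{equation}\label{eqn:G}
 G(M)=\frac1{4\pi}\int_{\{\xi\in\Sph:\,\xi\cdot M\xi>0\}}(3\xi\otimes\xi-I)\,d\xi.
\end{equation}
The map $G$ is continuous and homogeneous of degree zero, and its values are trace-free. It commutes with orthogonal changes of coordinates, so $G(M)$ is diagonal whenever $M$ is. The integrand has mean zero on $\Sph$, so $G(-M)=-G(M)$.

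\begin{lemma}[Evolution of the tidal tensor]\label{lem:ode}
The function $A(t)$ is Lipschitz. For large $t$ we have $ct\le|A(t)|\le Ct$ and, almost everywhere,
\begin{equation}\label{eqn:ode}
 \dot A=\frac k2\,G(A)+O\Big(\frac{\log t}t\Big).
\end{equation}
\end{lemma}
\begin{proof}
Writing \eqref{eqn:A} in polar coordinates gives
\[
 \dot A=\frac1{4\pi}\int_{\Sigma_t}(3\xi\otimes\xi-I)\,d\xi.
\]
The integrand is even. By \eqref{eqn:k}, $|\dot A-\frac k2G(A)|$ is thus bounded by a constant times the area of $\{\xi\in\Sph:|q_t(\xi)|\le C_0\}$.

This area is at most three times the volume of $\{y\in B_1:|y\cdot Ay|\le2C_0\}$. Diagonalize $A$ and fix the coordinate belonging to $\lambda_2$. By \eqref{eqn:eig}, a linear change of the other two coordinates, with bounded norm and bounded inverse, turns the condition into $|uv-s|\le C/|A|$. Here $s$ is fixed and $(u,v)$ lies in a bounded square. For each $u$, the admissible $v$ form an interval of length at most $C\min\{1,1/(|A||u|)\}$. Integrating, we find
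\[
 \Big|\dot A-\frac k2G(A)\Big|\le C\,\frac{\log|A|}{|A|}.
\]
By compactness of the unit sphere of trace-free matrices,
\begin{equation}\label{eqn:outward}
 G(A):A=\frac3{4\pi}\int_{\Sph}(\xi\cdot A\xi)_+\,d\xi\ge c|A|.
\end{equation}
Since $|A|\to\infty$, it follows that $c\le\frac d{dt}|A|\le C$ for large $t$. Both assertions follow.
\end{proof}

\subsection{The tide raised by a quadratic cone}

Part \ref{cone:a} of the next lemma is due to Andersson, Shahgholian and Weiss \cite[Section~4]{asw3}, who also obtained logarithmic asymptotics of the kind in part \ref{cone:c}. We give a short direct proof.

\begin{lemma}[Self-reproducing cones]\label{lem:cone}
\hfill
\begin{enumerate}[label=\rm(\alph*)]
\item\label{cone:a} If $G(M)$ is a multiple of $M$, then $M$ has a repeated eigenvalue or a zero eigenvalue.
\item\label{cone:b} $G(\diag(1,1,-2))=\frac1{3\sqrt3}\diag(1,1,-2)$ and $G(\diag(1,0,-1))=\frac1\pi\diag(1,0,-1)$.
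\item\label{cone:c} For small $\varepsilon>0$, the matrix $G=G(\diag(1-\varepsilon,\varepsilon,-1))$ satisfies $G_{22}\ge c\,\varepsilon\log(1/\varepsilon)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Up to sign, scaling and rotation, an invertible trace-free symmetric matrix is $M=\diag(a_1,a_2,-1)$ with $a_1\ge a_2>0$ and $a_1+a_2=1$. Set
\[
 \Lambda(\phi)=\big(a_2(1+a_1)\cos^2\phi+a_1(1+a_2)\sin^2\phi\big)^{1/2}.
\]
We claim that
\begin{equation}\label{eqn:Gformula}
 \frac{G_{11}}{a_1}=\frac1{2\pi(1+a_1)}\int_0^{2\pi}\frac{\sin^2\phi}{\Lambda}\,d\phi,\qquad
 \frac{G_{22}}{a_2}=\frac1{2\pi(1+a_2)}\int_0^{2\pi}\frac{\cos^2\phi}{\Lambda}\,d\phi.
\end{equation}
In \eqref{eqn:G} we may integrate over the two complementary caps and change the sign. Central projection maps the upper cap onto the ellipse $E=\{a_1y_1^2+a_2y_2^2<1,\ y_3=1\}$, with $d\xi=|y|^{-3}dy_1dy_2$. Since $(3\xi_1^2-1)|y|^{-3}=-\partial_1(y_1|y|^{-3})$, Green's theorem gives
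\[
 G_{11}=\frac1{2\pi}\oint_{\partial E}\frac{y_1\,dy_2}{|y|^3}=\frac{a_1a_2}{2\pi}\int_0^{2\pi}\frac{\cos^2\phi}{\Lambda^3}\,d\phi.
\]
Here we have put $y_1=a_1^{-1/2}\cos\phi$ and $y_2=a_2^{-1/2}\sin\phi$, so that $|y|^2=\Lambda^2/(a_1a_2)$. The first formula in \eqref{eqn:Gformula} now follows from
\[
 \frac d{d\phi}\,\frac{\sin\phi\cos\phi}{\Lambda}=a_2(1+a_1)\frac{\cos^2\phi}{\Lambda^3}-\frac{\sin^2\phi}{\Lambda}.
\]
The second is obtained by exchanging the indices.

Suppose $a_1>a_2$. Then $1/\Lambda$ is a strictly increasing function of $\cos2\phi$, so the second integral in \eqref{eqn:Gformula} is larger than the first. Its prefactor is larger too. Hence $G_{22}/a_2>G_{11}/a_1$, which proves \ref{cone:a}.

For \ref{cone:b}, first take $a_1=a_2=\frac12$, when $\Lambda=\sqrt3/2$, and then let $a_2\to0$, when $\Lambda\to|\sin\phi|$. For \ref{cone:c}, insert $\Lambda^2\le2(a_2+\sin^2\phi)$ into the second formula in \eqref{eqn:Gformula}.
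\end{proof}

\subsection{Convergence}

\begin{lemma}[Unique limit]\label{lem:limit}
The limit $A_\infty=\lim_{t\to\infty}A(t)/t$ exists and is nonzero. It satisfies $A_\infty=\frac k2G(A_\infty)$.
\end{lemma}
\begin{proof}
Let $Z=\frac12(A_{11}-A_{22})+iA_{12}$ and $\alpha=|Z|$. After a rotation about $e_3$, determined by $\arg Z$ when $Z\neq0$, the matrix $A$ becomes
\[
 M(\alpha,\beta)=\diag\big(\tfrac12\beta+\alpha,\ \tfrac12\beta-\alpha,\ -\beta\big).
\]
By \eqref{eqn:beta}, for large $t$ we can write $(\alpha,\beta)=\sigma(\sin\psi,\cos\psi)$ with $0\le\psi\le\pi/2$. By Lemma~\ref{lem:ode}, $ct\le\sigma\le Ct$. Define continuous functions $\alpha^*,\beta^*$ of $\psi$ by
\[
 G\big(M(\sin\psi,\cos\psi)\big)=M(\alpha^*,\beta^*),
\]
and set $f=\alpha^*\cos\psi-\beta^*\sin\psi$. Then \eqref{eqn:ode} gives, almost everywhere,
\[
 \dot\alpha=\frac k2\alpha^*+O\Big(\frac{\log t}t\Big),\qquad\dot\beta=\frac k2\beta^*+O\Big(\frac{\log t}t\Big).
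\]
The first equation also holds almost everywhere on $\{\alpha=0\}$, where $\dot\alpha=0$ and $\alpha^*=0$. Therefore
\[
 \dot\psi=\frac{k}{2\sigma}f(\psi)+E(t),\qquad E(t)=O\Big(\frac{\log t}{t^2}\Big).
\]
By Lemma~\ref{lem:cone}\ref{cone:a}, $f$ can vanish only where $\tan\psi\in\{0,\frac12,\frac32,\infty\}$.

Put $\tilde\psi(t)=\psi(t)+\int_t^\infty E$. Then $\tilde\psi-\psi\to0$, and $\tilde\psi$ has derivative $kf(\psi)/2\sigma$. If $\tilde\psi$ did not converge, it would cross some level $\psi_0$ with $f(\psi_0)\ne0$ in both directions at arbitrarily late times. This is impossible, because at late times its derivative has the sign of $f(\psi_0)$ whenever $\tilde\psi$ is close to $\psi_0$. So $\psi$ converges.

If the limit of $\psi$ is $0$, then $A/|A|$ converges, whatever the behavior of $\arg Z$. Otherwise $\alpha\ge ct$ for large $t$. The contribution of $G(A)$ to $\dot Z$ is a real multiple of $Z$, so \eqref{eqn:ode} gives $\frac d{dt}\arg Z=O(t^{-2}\log t)$. Hence $\arg Z$ converges, and again $A/|A|$ converges.

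Call the limit $\hat A$. By \eqref{eqn:ode}, $A(t)/t\to A_\infty:=\frac k2G(\hat A)$, which is nonzero by \eqref{eqn:outward}. Then $\hat A=A_\infty/|A_\infty|$, and so $G(\hat A)=G(A_\infty)$.
\end{proof}

Limits with a zero eigenvalue are so unstable that the corresponding eigenvalue of $A(t)$ cannot grow at all.

\begin{lemma}[The middle eigenvalue]\label{lem:middle}
If $\det A_\infty=0$, then $\lambda_2(t)$ remains bounded as $t\to\infty$.
\end{lemma}
\begin{proof}
For large $t$ the eigenvalue $\lambda_2$ is simple, and $\lambda:=|\lambda_2|=o(t)$. Its derivative is $\dot\lambda_2=v\cdot\dot Av$, where $v$ is a corresponding unit eigenvector. Apply Lemma~\ref{lem:cone}\ref{cone:c} to $A/|\lambda_3|$ if $\lambda_2>0$, and to $-A/\lambda_1$ if $\lambda_2<0$. In both cases $\varepsilon$ is comparable to $\lambda/t$. By \eqref{eqn:ode},
\[
 t\dot\lambda\ge2c_1\lambda\log(t/\lambda)-C_1\log t
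\]
for almost every large $t$ with $\lambda>0$.

Fix $\lambda^*=2C_1/c_1$. The function $s\log(t/s)$ is increasing for $0<s<t/e$. So if $t$ is large and $\lambda\ge\lambda^*$, then
\[
 c_1\lambda\log(t/\lambda)\ge c_1\lambda^*\log(t/\lambda^*)\ge C_1\log t.
\]
Also $c_1\log(t/\lambda)\ge2$, since $\lambda=o(t)$. Together these give $t\dot\lambda\ge2\lambda$. If $\lambda$ exceeded $\lambda^*$ at some late time, it would therefore grow at least like $t^2$ from then on. This contradicts $\lambda=o(t)$.
\end{proof}

\begin{proposition}[Cones, dimples and edges]\label{prop:thick}
If $b(0)=\infty$, then the origin is a cone, a dimple or an edge, with the convergence stated in Theorem~\ref{thm:main}\ref{main:class}.
\end{proposition}
\begin{proof}
By Lemmas~\ref{lem:limit} and \ref{lem:cone}\ref{cone:a}, the eigenvalues of $A_\infty$ are a positive multiple of $(2,-1,-1)$, $(1,1,-2)$ or $(1,0,-1)$. By \eqref{eqn:beta}, the eigenvalue belonging to $e_3$ is nonpositive. If it were zero, we would have $\lambda_2=-\beta\to-\infty$, contrary to Lemma~\ref{lem:middle}. So it is negative.

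After a rotation about $e_3$, the matrix $A_\infty$ is therefore a positive multiple of
\[
 \diag(2,-1,-1),\qquad\diag(1,1,-2),\qquad\text{or}\qquad\diag(1,0,-1).
\]
In the second case $k=2$ by Lemma~\ref{lem:fill}\ref{fill:c}. The identity $A_\infty=\frac k2G(A_\infty)$ and Lemma~\ref{lem:cone}\ref{cone:b} show that $Q(y)=\frac12y\cdot A_\infty y$ is as listed in Theorem~\ref{thm:main}. Now \eqref{eqn:taylor} gives \eqref{eqn:asym}, and also
\[
 V_r(y):=\frac{V(ry)}{r^2\log(1/r)}\longrightarrow Q(y)\qquad\text{in }C^1_{\rm loc}(\R^3).
\]

Since $V(\pm re_1)>0$ for small $r$, Lemma~\ref{lem:fill} shows that exactly $k$ of the two points $\pm re_1$ lie in $D$, and that the choice does not depend on $r$. We may assume that $re_1\in D$. Every compact subset of a component of $\{Q>0\}$ is contained in a compact connected subset of that component which contains $e_1$ or $-e_1$. On this set $V_r>0$ for small $r$. Hence compact subsets of $K$ eventually lie in $r^{-1}D$, and compact subsets of $\{Q>0\}\setminus K$ are eventually disjoint from it. So are compact subsets of $\{Q<0\}$.

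Near a point where $Q=0$ and $\nabla Q\ne0$, the set $\{V_r>0\}$ is the connected region on one side of a $C^1$ graph, and this graph converges to $\{Q=0\}$ in $C^1$. By Lemma~\ref{lem:fill}\ref{fill:a}, the region is contained in $r^{-1}D$ if the point is on $\partial K$, and is disjoint from $r^{-1}D$ otherwise. The remaining set $\{\nabla Q=0\}$ is a null subset of $\overline K$. This proves the stated convergence.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part \ref{main:reg} is Lemma~\ref{lem:regular}. Part \ref{main:class} follows from Propositions~\ref{prop:needle} and \ref{prop:thick}. The four types are mutually exclusive, since their blow-up limits differ.

For \ref{main:size}, let $a\in S$. Since $\nabla V$ vanishes on $S$, the expansions in \ref{main:class} show that
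\begin{equation}\label{eqn:tangent}
 \text{every limit of $\frac{x-a}{|x-a|}$, as $x\to a$ in $S$, lies in $\ker\nabla^2Q$ or in $\ker M$,}
\end{equation}
according to the type of $a$. The kernel is trivial for cones and dimples, which are therefore isolated. In the other two cases it is a line in $\Pi$.

Consequently, for each $a\in S$ there are an integer $n$ and a unit vector $v$, from a fixed countable dense set of horizontal directions, such that
\[
 |(x-a)\cdot v^\perp|\le|(x-a)\cdot v|\qquad\text{for }x\in S\cap B_{1/n}(a).
\]
A set of points with the same $n$ and $v$, and with diameter less than $1/n$, lies on a Lipschitz graph. Countably many such sets cover $S$.

Finally, if $D$ has infinitely many components, then some point has the property that each of its neighborhoods meets infinitely many of them. This point lies on $\partial D$. By Lemmas~\ref{lem:regular} and \ref{lem:fill}\ref{fill:a}, it must be a needle point.
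\end{proof}

\subsection{Figures of revolution}

\begin{lemma}[Compactness]\label{lem:compact}
Let $D_n$ be figures of equilibrium with the same volume, contained in a fixed ball. Along a subsequence, $D_n$ converges in measure to a figure of equilibrium $D$, with $p_n\to p$ uniformly and $V_n\to V$ in $C^1_{\rm loc}$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:pressure} the $\omega_n$ are bounded. Along a subsequence, $\omega_n\to\omega$ and $1_{D_n}\to\chi$ weak-$*$ in $L^\infty$. Then $V_n\to V$ in $C^1_{\rm loc}$, where $V$ is the potential \eqref{eqn:V} with density $\chi$. The $p_n$ are uniformly Lipschitz, so we may assume that $p_n\to p$ uniformly. In the limit, $\nabla p=\chi\nabla V$.

On $\{p>0\}$ we have $\chi=1$. On $\{p=0\}$ we have $\chi\nabla V=0$ almost everywhere. The bound \eqref{eqn:b0} passes to the limit, so $\nabla V\ne0$ almost everywhere in the ball. Hence $\chi=1_{\{p>0\}}$. Weak convergence of indicator functions to an indicator function implies convergence in measure.
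\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:axi}]
Let $a\in S$ lie off the axis. Its whole circle belongs to $S$. By \eqref{eqn:tangent}, $a$ is an edge or a needle point, and the corresponding kernel is the tangent line to the circle. Rotating points of $D$ about the axis, we obtain points of $D$ which tend to $a$ within the meridian plane through $a$. This plane is orthogonal to the kernel, so $a$ is not a needle point. By \eqref{eqn:tangent} again, $a$ is isolated among the singular points in its meridian plane.

If the origin is singular, then $Q$ or $M$ is invariant under rotations about the axis. Only the dimple has this property, and dimples are isolated. Since $S$ is compact, \ref{axi:one} follows from these observations and Theorem~\ref{thm:main}\ref{main:size}.

For \ref{axi:limit}, apply Lemma~\ref{lem:compact} and assume that $a_n\to a$. The limit $D$ is a figure of revolution, $p(a)=0$, and $\nabla V(a)=0$. In particular $a\in\Pi$. By \ref{axi:one}, it suffices to show that $a\in\overline D$.

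Since $D_n$ is connected, the radii of the points of $D_n\cap\Pi$ form an interval $I_n$, and $|a_n'|\in\overline{I_n}$. The lengths of these intervals are bounded below, because the volume is fixed and the $D_n$ are uniformly bounded. Passing to a subsequence, we may assume that their endpoints converge. If $a\notin\overline D$, there is then an open annulus in $\Pi\setminus\overline D$ which lies in $D_n$ for all large $n$. On this annulus $V_n-p_n$ is constant and $p_n\to0$, so $V$ is constant. But \eqref{eqn:poisson} and \eqref{eqn:b0} give $\Delta'V=2\omega^2-\partial_3^2V>0$ there, a contradiction.
\end{proof}

\subsection{Tips of lobes}

\begin{proof}[Proof of Theorem~\ref{thm:tips}]
Let $w=-\partial_\vartheta V=-\partial_\vartheta U_D$. In the sector $0<\vartheta<\pi/m$ of $\R^3$ we have
\[
 -\Delta w=\nu:=-\partial_\vartheta1_D\ge0.
\]
The measure $\nu$ is nonzero, since $D$ is not a figure of revolution. The continuous function $w$ vanishes on the boundary of the sector and at infinity, so it is positive in the sector.

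Let $a=(\varrho_0,0,0)\in S$ with $\varrho_0>0$, and use the coordinates $y=x-a$ and the notation of Section~\ref{sec:tidal}. By the two reflection symmetries, $A_r$ is diagonal. Comparison with a harmonic function in a half-ball and the Hopf lemma give
\begin{equation}\label{eqn:hopf}
 w\ge cy_2\qquad\text{for small $|y|$ with }y_2>0.
\end{equation}
Also $w=y_2\partial_1V-(\varrho_0+y_1)\partial_2V$, and therefore
\begin{equation}\label{eqn:w}
 \frac{w(re_2)}r=-\varrho_0\,\frac{\partial_2V(re_2)}r+o(1)=-\varrho_0(A_r)_{22}+O(1).
\end{equation}

At a needle point, \eqref{eqn:hopf} and \eqref{eqn:w} would give $M_{22}<0$. Since $M_{33}<0$ and $\tr M\ge0$, the diagonal matrix $M$ would be invertible, which it is not. So Proposition~\ref{prop:thick} applies. By \eqref{eqn:w}, $(A_r)_{22}$ is bounded above, and hence $(A_\infty)_{22}\le0$. This leaves a cone with axis $e_1$, or an edge parallel to $e_2$.

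Suppose that $a$ is such an edge. By Lemma~\ref{lem:middle}, $(A_r)_{22}$ is bounded, and so $w(re_2)/r$ is bounded. Let $T$ be a component of
\[
 \{y':|y_1|<y_2<2|y_1|,\ |y'|<\delta\}
\]
on a side of the edge which is filled with fluid, where $\delta$ is small. By the convergence of the blow-ups, $h$ is comparable to $|y'|$ on $T$. Over $T$ the upper surface is a $C^1$ graph on which $V=0$, and the restriction of $\nu$ to this graph is $-\partial_\vartheta h\,dy'$. Implicit differentiation, \eqref{eqn:hopf} and \eqref{eqn:asym} give
\[
 -\partial_\vartheta h=\frac{w}{-\partial_3V}\ge\frac{c}{\log(1/|y'|)}.
\]
Therefore
\begin{equation}\label{eqn:diverge}
 \int_{B_{C\delta}\cap\{y_2>0\}}\frac{y_2}{|y|^3}\,d\nu\ge c\int_T\frac{dy'}{|y'|^2\log(1/|y'|)}=\infty.
\end{equation}

Let $H$ be the Green function of a fixed half-ball centered at $a$ and contained in the sector. Near $a$ it differs from the Green function of the half-space $\{y_2>0\}$ by $O(x_2y_2)$. The calculation which gave \eqref{eqn:harnack} then shows that $H(re_2,y)\ge cry_2/|y|^3$ for $r\le|y|\le C\delta$, provided $\delta$ is small. Since $w$ is nonnegative and superharmonic, it dominates the Green potential of $\nu$. By \eqref{eqn:diverge}, $w(re_2)/r\to\infty$, a contradiction.
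\end{proof}

\end{document}
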